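\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\av}{av}

\title{Invertibility of a random sign matrix\\ under limited independence within rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
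\maketitle

\begin{abstract}
By a theorem of Koml\'os, an $n\times n$ matrix of independent random signs is invertible with high probability. We determine how much independence is needed inside the rows when the rows themselves are independent. Six-wise independence suffices, and five-wise independence does not. More precisely, if the rows are identically distributed and four-wise independent, then the matrix is invertible with high probability if and only if, with high probability, no two rows agree up to sign. In particular, $n$ random codewords of a binary linear code $C$ of length $n$ and dual distance at least $5$, written as sign vectors, form a basis of $\R^n$ with high probability exactly when $|C|/n^2\to\infty$. For Gold codes, the singularity probability tends to $1-e^{-1/2}$. The Littlewood--Offord inequality fails in this setting. We replace it by comparing averages of nonnegative polynomials over the orthogonal complement of the exposed rows with their averages over the whole sphere. Finally, we show that six-wise independence also suffices for the central limit theorem for the log-determinant.
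\end{abstract}

\section{Introduction}

\subsection{Random sign matrices and limited independence}

A square matrix of independent uniform signs is singular with probability tending to zero as its size grows (Koml\'os \cite{Ko}). The probability is in fact exponentially small (Kahn, Koml\'os, and Szemer\'edi \cite{KKS}), and equals $(1/2+o(1))^n$ for $n\times n$ matrices (Tikhomirov \cite{Ti}). The classical argument exposes the rows one at a time and bounds the chance that a new row falls into the span of the earlier ones. For the last rows, it uses the Littlewood--Offord inequality: a random sign vector is unlikely to be orthogonal to a fixed vector of large support.

A random vector in $\{-1,1\}^n$ is \emph{$k$-wise independent} if any $k$ of its coordinates are independent and uniform. The standard example is a uniformly random word of a binary linear code of dual distance greater than $k$, with the bits written as signs. Such a vector can be generated from $O(k\log n)$ random bits \cite{ABI}.

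Matrices whose rows are independent random codewords were studied by Babadi, Ghassemzadeh, and Tarokh \cite{BGT,BT}, and the global behavior of their singular values is well understood. Answering a question of Babadi and Tarokh, Xia and Xiong \cite{XX} proved that dual distance $5$ suffices for the Marchenko--Pastur law, whereas dual distance $4$ does not \cite{BGT}. Rates of convergence are given in \cite{CTX}, and local laws under strong concentration of quadratic forms in \cite{MM}.

Results of this kind do not detect a single vanishing singular value, and the classical argument for invertibility breaks down because the Littlewood--Offord inequality is false under limited independence (cf.~\cite{BGP}). For example, let $n$ be even with $3n-2=s^2$ for an integer $s$. Choose a number $S$ equal to each of $s$ and $-s$ with probability $n/(2s^2)$, and to $0$ otherwise. Then choose $X$ uniformly among the sign vectors with coordinate sum $S$. The coordinates of $X$ are exchangeable, and the first five moments of $S$ are those of a sum of $n$ independent signs. Hence $X$ is $5$-wise independent. Nevertheless, it lies in one fixed hyperplane with probability close to $2/3$.

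Invertibility has been proved for particular kinds of dependent rows, such as rows with a prescribed sum \cite{Ng}, and under geometric conditions on the row distribution \cite{CP}. This leaves the question of whether Koml\'os's theorem holds for rows that are merely $k$-wise independent, and what the least such $k$ is. It is the counterpart, for invertibility, of the question of Babadi and Tarokh. We have not seen it recorded as a conjecture, but to our knowledge it was open for every constant $k\ge6$.

\subsection{Our contribution: The exact threshold}

We call a random $n\times n$ sign matrix $A$ \emph{row-wise $k$-independent} if its rows $X_1,\ldots,X_n$ are mutually independent and each of them is $k$-wise independent. The rows may have different distributions. Ranks are taken over $\R$, and the \emph{corank} of $A$ is $n$ minus its rank. Asymptotic statements refer to a sequence of such matrices with $n\to\infty$, and \emph{with high probability} means with probability $1-o(1)$. The \emph{collision probability} of a random vector $X$ is
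$$
\col(X)=\sum_x\Prob[X=x]^2.
$$

\paragraph{Invertibility.}
A $4$-wise independent vector always has collision probability at most $3/n^2$. If this order of magnitude is attained, then two out of $n$ independent samples coincide with probability bounded away from zero. We show that anything smaller already guarantees invertibility.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $A$ be row-wise $4$-independent. If $\max_i\col(X_i)=o(n^{-2})$, then $A$ is invertible with high probability.
\end{theorem}

This leads to an answer for every value of $k$.

\begin{theorem}\label{thm:threshold}\hfill
\begin{enumerate}[\bf 1.]
\item A row-wise $6$-independent matrix is invertible with high probability.
\item The expected corank of a row-wise $4$-independent matrix is bounded by an absolute constant. If the rows are identically distributed, then the matrix is invertible with high probability if and only if, with high probability, no two rows agree up to sign.
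\item For all large $n$, there are row-wise $5$-independent matrices that are singular with probability bounded away from zero. For $n$ a power of $2$, there are row-wise $3$-independent matrices of expected corank $(1/e+o(1))n$.
\end{enumerate}
\end{theorem}

The examples in Part 3 come from standard codes; the new content is in Parts 1 and~2.

\paragraph{The size of the determinant.}
For fully independent entries, the logarithm of the absolute value of the determinant is asymptotically normal; see Girko \cite{Gi} and Nguyen and Vu \cite{NV}. This law also survives.

\begin{theorem}\label{thm:log}
Let $A$ be row-wise $4$-independent, and suppose that $\max_{i\ne k}|\ip{X_i}{X_k}|/n\to0$ in probability. Then
$$
\frac{\log|\det A|-\frac12\log (n-1)!}{\sqrt{\frac12\log n}}
$$
converges in distribution to the standard normal law. In particular, this holds for row-wise $6$-independent matrices.
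\end{theorem}

These results are qualitative. We do not determine the rate at which the singularity probability tends to zero, nor the distribution of the least singular value.

\section{Proof strategy and further implications}\label{s:strategy}

\subsection{Proof overview of the Main Theorem: Spherical averages}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and add subscripts when $C$ depends on parameters. The notation $\E[Z;\mathcal E]$ stands for $\E[Z\one_{\mathcal E}]$.

Expose the rows in the order $X_n,X_{n-1},\ldots,X_1$, and define subspaces
$$
\R^n=V_n\supset V_{n-1}\supset\cdots\supset V_0,\qquad \dim V_j=j,
$$
as follows. Let $P_j$ be the orthogonal projection onto $V_j$, and put $u_j(y)=|P_jy|^2$. If $P_jX_j\ne0$, set $e_j=P_jX_j/|P_jX_j|$. Otherwise, let $e_j$ be a unit vector of $V_j$ selected by a fixed rule. Then set $V_{j-1}=V_j\cap e_j^\perp$.

The space $V_j$ is determined by $X_{j+1},\ldots,X_n$ and is orthogonal to these rows. The rows form a triangular system in the orthonormal basis $e_n,\ldots,e_1$. Consequently,
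\begin{equation}\label{eq:det}
(\det A)^2=\prod_{j=1}^n u_j(X_j),\qquad \operatorname{corank}A\le\#\{j:u_j(X_j)=0\}.
\end{equation}
Until the end of Section~\ref{ss:structure}, $A$ is an arbitrary row-wise $4$-independent matrix.

A \emph{test vector at time $j$} is a $4$-wise independent sign vector that is independent of $(X_{j+1},\ldots,X_n)$. The row $X_j$ is one example. For $0<\eta\le1$, two sign vectors $x,y$ are \emph{$\eta$-close} if $|\ip xy|>\eta n$. Note that no two sign vectors are $1$-close.

Chebyshev's inequality gives $\Prob[u_j(X_j)=0]\le2/j$. This bound is not summable, and it does not tend to zero for a fixed $j$. We deal with these two problems separately. The first is solved by using the randomness of $V_j$.

\begin{lemma}\label{lem:dist}
Let $Y$ be a test vector at time $j\ge1$, and put $z=u_j(Y)/j-1$. Let $\cD$ be the event that $Y$ is $\eta$-close to none of $X_{j+1},\ldots,X_n$. Then
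$$
\E\big[z^4;\,|z|\le1,\ \cD\big]+\Prob\big[|z|>1/2,\ \cD\big]\lesssim\frac{\eta^2}{n}+j^{-5/3}.
$$
\end{lemma}

For the second problem, we start from an observation of Sudakov \cite{Su} and of Diaconis and Freedman \cite{DF}: under weak assumptions, a random vector looks Gaussian in \emph{most} directions. We must show that $V_j$ avoids the exceptional directions. These are detected by nonnegative polynomials of bounded degree, so the following fact is enough. We write $\av_VG$ for the average of a function $G$ over the unit sphere of a subspace $V$.

\begin{proposition}\label{prop:av}
For every $d$ and every $\varepsilon>0$ there is $L=L(d,\varepsilon)$ with the following property. If $G$ is a fixed nonnegative homogeneous polynomial of degree $d$ on $\R^n$ and $2\le j\le n$, then
$$
\Prob\big[\av_{V_j}G>L\av_{\R^n}G\big]\le\varepsilon.
$$
\end{proposition}

This proposition yields our substitute for the Littlewood--Offord inequality.

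\begin{lemma}\label{lem:last}
For every fixed $j\ge1$ and every $\varepsilon>0$, there is $t>0$ such that $\Prob[u_j(X_j)\le t]\le\varepsilon$ for all sufficiently large $n$.
\end{lemma}

For independent entries, the concentration of the distances $\sqrt{u_j(X_j)}$ and the Gaussian behavior of the last few projected rows were exploited by Tao and Vu \cite{TV1,TV2}. Their arguments rest on the independence of the coordinates of the new row. In ours, the earlier rows supply the missing randomness.

Together, Lemmas \ref{lem:dist} and \ref{lem:last} locate all linear relations between the rows.

\begin{theorem}\label{thm:structure}
For every $\varepsilon>0$ there are $\eta\in(0,1)$ and $K$ such that, for all sufficiently large $n$, the following holds with probability at least $1-\varepsilon$. There are at most $K$ pairs of $\eta$-close rows, these pairs are disjoint, and every linear relation between the rows of $A$ involves only rows from these pairs.
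\end{theorem}

The Main Theorem then follows by a first moment computation involving boundedly many rows.

\subsection{Matrices from linear codes}

For a binary linear code $C$ of length $n$, let $A_C$ be the sign matrix whose $n$ rows are independent uniformly random words of $C$. The collision probability of a row is $1/|C|$.

\begin{corollary}\label{cor:codes}
Let $C=C_n$ be binary linear codes of dual distance at least $5$.
\begin{enumerate}[\bf 1.]
\item $A_C$ is invertible with high probability if and only if $|C|/n^2\to\infty$.
\item Suppose that every nonconstant word of $C$ contains each of the two symbols at least $D$ times, where $D=D_n\to\infty$. Then, with high probability, the rank of $A_C$ equals the number of its distinct rows up to sign.
\end{enumerate}
\end{corollary}

Consider, for instance, the Gold codes, the basic example in \cite{BGT}. For odd $m\ge5$, they have length $n=2^m-1$, size $4^m$, dual distance $5$, and nonzero weights $2^{m-1}$ and $2^{m-1}\pm2^{(m-1)/2}$. Part 2 reduces the rank to the birthday problem. Hence the corank of $A_C$ is asymptotically Poisson with mean $1/2$, and the singularity probability tends to $1-e^{-1/2}$.

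\subsection{Organization of the paper}

Section~\ref{s:moments} collects the moment estimates for a single exposure step. Lemma~\ref{lem:dist} is proved in Section~\ref{s:dist}, and Proposition~\ref{prop:av} and Lemma~\ref{lem:last} in Section~\ref{s:sphere}. Section~\ref{s:main} derives Theorem~\ref{thm:structure}, the Main Theorem, and their consequences. Section~\ref{s:log} contains the proof of Theorem~\ref{thm:log}.

\section{Moment estimates}\label{s:moments}

\subsection{Four-wise independent vectors}

We write $\|M\|$ for the Frobenius norm of a matrix and $b_1,\ldots,b_n$ for the standard basis of $\R^n$. Let $X$ and $Y$ be independent $4$-wise independent sign vectors. A polynomial of degree at most $4$ has the same mean at $X$ as at a uniform sign vector. Therefore, for every vector $v$ and every symmetric matrix $M$,
\begin{gather}
\E\ip Xv^2=|v|^2,\qquad \E\ip Xv^4\le3|v|^4,\label{eq:lin}\\
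\E X^\top MX=\tr M,\qquad \Var(X^\top MX)=2\|M\|^2-2\sum_aM_{aa}^2.\label{eq:quad}
\end{gather}
Applying \eqref{eq:lin} to $X$ and then \eqref{eq:quad} to $Y$, we obtain
\begin{equation}\label{eq:bil}
\E(X^\top MY)^4\le3\,\E|MY|^4\le9\|M\|^4.
\end{equation}
Finally, let $R$ be a homogeneous quartic polynomial, possibly vector-valued, and let $g$ be a standard Gaussian vector. The only quartic monomials whose means at $X$ and at $g$ differ are the fourth powers. Hence
\begin{equation}\label{eq:quartic}
\E R(X)=\E R(g)-2\sum_aR(b_a).
\end{equation}

\subsection{Exposing one row}

Let $\E_j$ and $\Prob_j$ denote integration over $X_j$ alone, with all other random vectors held fixed. Define
$$
\cG_j=\big\{|u_j(X_j)-j|\le j/2\big\},\qquad
\beta_j=\Prob_j[\cG_j^c],\qquad
\Delta_j=\E_j[e_je_j^\top]-P_j/j.
$$
Both $\beta_j$ and $\Delta_j$ are determined by $V_j$, and $\tr\Delta_j=0$.

\begin{lemma}\label{lem:step}
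For every value of $V_j$ and every $y\in\R^n$,
\begin{gather}
\beta_j\le\frac8j,\qquad \|\Delta_j\|^2\le\frac{16}{j^3}+\frac{2\beta_j}{j}\le\frac{32}{j^2},\label{eq:Delta}\\
\E_j\big[\ip y{e_j}^4;\cG_j\big]\le\frac{12\,u_j(y)^2}{j^2},\qquad
\E_j\big[\ip y{e_j}^2;\cG_j\big]\ge\Big(1-\frac{10}{\sqrt j}\Big)\frac{u_j(y)}j.\label{eq:good}
\end{gather}
\end{lemma}

\begin{proof}
Write $u=u_j(X_j)$ and $e=e_j$. By \eqref{eq:quad}, $\E_j(u-j)^2\le2j$, which gives the bound on $\beta_j$.

Since $\E_j[u\,ee^\top]=P_j$, we have $\Delta_j=\E_j[(1-u/j)ee^\top]$. Suppose that $\Delta_j\ne0$, and put $M=\Delta_j/\|\Delta_j\|$. This matrix is symmetric and traceless, and $M=P_jMP_j$. On $\cG_j$ we have $|e^\top Me|\le2|X_j^\top MX_j|/j$, and always $|e^\top Me|\le1$. By \eqref{eq:quad} and the Cauchy--Schwarz inequality,
$$
\|\Delta_j\|^2=\big(\E_j[(1-u/j)\,e^\top Me]\big)^2\le\frac2j\Big(\frac8{j^2}+\beta_j\Big).
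$$

In \eqref{eq:good} we may assume that $y$ is a unit vector of $V_j$. Put $\zeta=\ip y{X_j}$, so that $\ip ye^2=\zeta^2/u$ on $\cG_j$. The first bound follows from \eqref{eq:lin}. On $\cG_j$ we also have $|1/u-1/j|\le2|u-j|/j^2$. Thus
$$
\E_j[\zeta^2/u;\cG_j]\ge\frac1j-\frac{\E_j[\zeta^2;\cG_j^c]}j-\frac{2\,\E_j[\zeta^2|u-j|]}{j^2}
\ge\frac1j-\frac{2\sqrt{24}}{j^{3/2}},
$$
again by the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Lemma \ref{lem:dist}}\label{s:dist}

When a row is exposed, the inner product of two projected vectors changes by the rule
\begin{equation}\label{eq:update}
\ip y{P_{i-1}y'}=\ip y{P_iy'}-\ip y{e_i}\ip{y'}{e_i}.
\end{equation}
We follow this evolution three times. Claim~\ref{cl:upper} shows that a projected vector is very unlikely to be too long. Claim~\ref{cl:pair} shows that two vectors that start far from parallel rarely become nearly parallel. With these at hand, we show that a projected test vector is rarely too short.

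We use the following elementary fact twice. Let $m\in\{4,6\}$, and suppose that nonnegative numbers $a_i,h_i$ satisfy
$$
a_{i-1}\le\Big(1-\frac mi+Ci^{-4/3}\Big)a_i+h_i\qquad(j<i\le n).
$$
Then
\begin{equation}\label{eq:rec}
\frac{a_j}{j^m}\lesssim_C\frac{a_n}{n^m}+\sum_{i=j+1}^n\frac{h_i}{i^m}.
\end{equation}
Indeed, $1-m/i\le(1-1/i)^m$ and $(i/(i-1))^m\le64$, so that
$$
\frac{a_{i-1}}{(i-1)^m}\le(1+64Ci^{-4/3})\frac{a_i}{i^m}+64\frac{h_i}{i^m},
$$
and the product of the factors $1+64Ci^{-4/3}$ converges.

\begin{claim}\label{cl:upper}
If $y$ is a fixed vector with $|y|^2=n$ and $r=\lceil\sqrt j\,\rceil+2$, then $\E(u_j(y)/j)^r\lesssim1$.
\end{claim}

\begin{proof}
Let $i>j$ and suppose that $u_i(y)>0$. Then $u_{i-1}(y)=(1-t)u_i(y)$, where $t=\ip y{e_i}^2/u_i(y)\in[0,1]$. We have
$$
(1-t)^r\le1-rt\one_{\cG_i}+\tfrac12r^2t^2\one_{\cG_i}.
$$
By \eqref{eq:good}, it follows that $\E_i(1-t)^r\le\exp(-r/i+10ri^{-3/2}+6r^2i^{-2})$. Since $(i/(i-1))^r\le\exp(r/i+2ri^{-2})$, we get
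$$
\E_i\Big(\frac{u_{i-1}(y)}{i-1}\Big)^r\le\exp\big(10ri^{-3/2}+8r^2i^{-2}\big)\Big(\frac{u_i(y)}i\Big)^r.
$$
This is trivially true if $u_i(y)=0$. The sum of the exponents over $i>j$ is $O(r/\sqrt j+r^2/j)=O(1)$, and $u_n(y)/n=1$.
\end{proof}

Call $y$ \emph{tame at time $j$} if $u_i(y)\le2i$ for all $i\ge j$. Conditioning on a test vector $Y$ at time $j$ and applying Claim~\ref{cl:upper} at the times $i\ge j$, we obtain
\begin{equation}\label{eq:tail}
\E\big[(u_j(Y)/j)^2;\,u_j(Y)>3j/2\big]\lesssim(2/3)^{\sqrt j},\qquad
\Prob[Y\text{ is not tame at time }j]\lesssim j^{-6}.
\end{equation}

\begin{claim}\label{cl:pair}
If $Y$ and $Y'$ are test vectors at time $j$ that are jointly independent of each other and of the exposed rows, then
$$
\E\big[\ip Y{P_jY'}^6;\ u_j(Y)\le2j,\ u_j(Y')\le2j,\ |\ip Y{Y'}|\le\eta n\big]\lesssim\frac{\eta^2j^6}{n^2}+j^3.
$$
\end{claim}

\begin{proof}
For $j\le i\le n$, let $\chi_i$ be the indicator of the event that $Y$ and $Y'$ are tame at time $i$ and are not $\eta$-close. Put $a_i=\E[\chi_i\ip Y{P_iY'}^6]$. By \eqref{eq:lin},
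$$
a_n\le\eta^2n^2\,\E\ip Y{Y'}^4\le3\eta^2n^4.
$$

Fix $i>j$, and write $c=\ip Y{P_iY'}$, $\xi=\ip Y{e_i}$, and $\xi'=\ip{Y'}{e_i}$. If $\chi_i=1$, then each of $|c|$, $\xi^2$, and $\xi'^2$ is at most $2i$. Conditionally on $X_i,\ldots,X_n$, the mean of $c^4$ is at most $9i^2$ by \eqref{eq:bil}, and the mean of $(\xi\xi')^4$ is at most $9$ by \eqref{eq:lin}.

Since $\chi_{i-1}\le\chi_i$, the rule \eqref{eq:update} and the binomial theorem give
\begin{equation}\label{eq:six}
a_{i-1}\le a_i-6\,\E[\chi_ic^5\xi\xi']+C\,\E[\chi_ic^4(\xi\xi')^2]+C\,\E[\chi_i(\xi\xi')^6].
\end{equation}
We estimate the three expectations in turn.

\smallskip\noindent\emph{The linear term.} The variables $\chi_i$ and $c$ do not depend on $X_i$, and $\E_i[\xi\xi']=c/i+Y^\top\Delta_iY'$. Thus the first expectation equals $a_i/i$ plus an error. By H\"older's inequality, \eqref{eq:bil}, and \eqref{eq:Delta}, the absolute value of the error is at most
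$$
\big(\E[\chi_i|c|^{20/3}]\big)^{3/4}\big(\E(Y^\top\Delta_iY')^4\big)^{1/4}
\lesssim\frac{(i^{2/3}a_i)^{3/4}}{i}=(i^{-4/3}a_i)^{3/4}(i^2)^{1/4}\le i^{-4/3}a_i+i^2.
$$

\smallskip\noindent\emph{The quadratic term.} If $\chi_i=1$, then $\E_i[(\xi\xi')^2;\cG_i]\le48$ by \eqref{eq:good} and the Cauchy--Schwarz inequality. So $\cG_i$ contributes at most $48\,\E c^4\lesssim i^2$. On $\cG_i^c$ we integrate over $Y$ and $Y'$ first. Using $\chi_ic^4\le4i^2c^2$ and the Cauchy--Schwarz inequality, we get at most $4i^2\cdot3i\cdot3$. As $\beta_i\le8/i$, this event also contributes $O(i^2)$.

\smallskip\noindent\emph{The last term.} We have $\chi_i(\xi\xi')^6\le4i^2(\xi\xi')^4$, and the mean of the right side is at most $36i^2$.

\smallskip
Therefore $a_{i-1}\le(1-6/i+Ci^{-4/3})a_i+Ci^2$, and \eqref{eq:rec} gives $a_j\lesssim\eta^2j^6/n^2+j^3$. By \eqref{eq:tail}, the event that $Y$ or $Y'$ is not tame adds at most $(2j)^6\cdot O(j^{-6})$ to the expectation in the claim.
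\end{proof}

We now turn to the lemma itself. For $j\le i\le n$, let $\chi_i$ now be the indicator of the event that $Y$ is tame at time $i$ and is $\eta$-close to none of $X_{i+1},\ldots,X_n$. Put $a_i=\E[\chi_i(u_i(Y)-i)^4]$, so that $a_n=0$.

Fix $i>j$, and write $w=u_i(Y)-i$, $\xi=\ip Y{e_i}$, and $\theta=\xi^2-1$. Then $u_{i-1}(Y)-(i-1)=w-\theta$. If $\chi_i=1$, then $|w|\le i$ and $\xi^2\le2i$. Let $\sigma$ be the indicator of the event that $Y$ is not $\eta$-close to $X_i$. Then $\chi_{i-1}\le\chi_i\sigma$, and
\begin{equation}\label{eq:four}
\sigma(w-\theta)^4\le w^4-4w^3\theta+8w^2\theta^2+3\sigma\theta^4.
\end{equation}
For $\sigma=1$, this follows from $4|w\theta^3|\le2w^2\theta^2+2\theta^4$. For $\sigma=0$, the right side equals $w^2(w-2\theta)^2+4w^2\theta^2\ge0$. We multiply \eqref{eq:four} by $\chi_i$ and again estimate three terms.

\smallskip\noindent\emph{The linear term.} We have $\E_i\theta=w/i+Y^\top\Delta_iY$. Since $\Delta_i$ is traceless, \eqref{eq:quad} and \eqref{eq:Delta} give
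$$
\big|\E[\chi_iw^3\theta]-a_i/i\big|\le\big(\E[\chi_iw^6]\big)^{1/2}\big(\E(Y^\top\Delta_iY)^2\big)^{1/2}\lesssim\sqrt{a_i}\le i^{-4/3}a_i+i^{4/3}.
$$

\smallskip\noindent\emph{The quadratic term.} We use $\theta^2\le\xi^4+1$ and $\E w^2\le2i$. By \eqref{eq:good}, $\E[\chi_iw^2\xi^4;\cG_i]\le48\,\E w^2$. Integrating over $Y$ first, we get $\E[\chi_iw^2\xi^4;\cG_i^c]\le3i^2\cdot8/i$. Hence $\E[\chi_iw^2\theta^2]\lesssim i$.

\smallskip\noindent\emph{The last term.} We use $\theta^4\le\xi^8+1$. Since $\chi_i\xi^8\le4i^2\xi^4$, the event $\cG_i^c$ contributes $O(i)$ as before. On $\cG_i$ we have $u_i(X_i)\le 2i$ and
$$
\chi_i\xi^8\le2i\,\chi_i\xi^6\le16i^{-2}\chi_i\ip Y{P_iX_i}^6.
$$
Claim~\ref{cl:pair}, applied at time $i$ with $Y'=X_i$, now gives $\E[\chi_i\sigma\theta^4]\lesssim\eta^2i^4/n^2+i$.

\smallskip
Altogether,
$$
a_{i-1}\le\Big(1-\frac4i+Ci^{-4/3}\Big)a_i+C\Big(\frac{\eta^2i^4}{n^2}+i^{4/3}\Big).
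$$
By \eqref{eq:rec}, $\E[\chi_jz^4]=a_j/j^4\lesssim\eta^2/n+j^{-5/3}$. The left side in Lemma~\ref{lem:dist} is at most $17\,\E[\chi_jz^4]$ plus twice the probability that $Y$ is not tame. In view of \eqref{eq:tail}, the lemma is proved. \qed

\section{Spherical averages and the last rows}\label{s:sphere}

\subsection{Averaging over a random equator}

We recall some standard facts about spherical harmonics; see \cite[Chapter~2]{AH}. Let $V$ be a Euclidean space of dimension $j\ge3$, and equip its unit sphere with the uniform probability measure. The restriction to the sphere of a polynomial of degree $d$ is an orthogonal sum of spherical harmonics of degrees $0,\ldots,d$. The space of harmonics of degree $\ell$ has dimension $N_\ell\le j^\ell$.

The associated Legendre polynomial, normalized by $Q_\ell(1)=1$, is
$$
Q_\ell(t)=\E\big(t+\mathrm i\sqrt{1-t^2}\,\omega\big)^\ell,
$$
where $\omega$ is one coordinate of a uniform unit vector in $\R^{j-1}$. In particular, $Q_\ell$ has the parity of $\ell$, and for $|t|\le1$,
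\begin{equation}\label{eq:Q}
Q_2(t)=\frac{jt^2-1}{j-1},\qquad |Q_\ell(t)|\lesssim_\ell|t|^\ell+j^{-\ell/2}.
\end{equation}
For a unit vector $e\in V$, let $\Phi_\ell(e)$ be the function $\sqrt{N_\ell}\,Q_\ell(\ip e\cdot)$ on the sphere. It is a harmonic of degree $\ell$. For every harmonic $H$ of degree $\ell$, the addition formula and Funk's formula read
\begin{gather}
\ip{\Phi_\ell(e)}{\Phi_\ell(e')}_{L^2}=Q_\ell(\ip e{e'}),\qquad H(e)=\sqrt{N_\ell}\,\ip H{\Phi_\ell(e)}_{L^2},\label{eq:add}\\
\av_{V\cap e^\perp}H=Q_\ell(0)H(e).\label{eq:funk}
\end{gather}

We also need that a homogeneous polynomial $G$ of degree $d$ satisfies
\begin{equation}\label{eq:hyper}
\|G\|_{L^2}\le3^d\|G\|_{L^1}
\end{equation}
on the sphere. For the Gaussian measure, this follows by H\"older's inequality from the hypercontractive bound $\|G\|_{L^4}\le3^{d/2}\|G\|_{L^2}$ \cite[Chapter~5]{Ja}. It passes to the sphere because the length and the direction of a Gaussian vector $g$ are independent and $\E|g|^d\le(\E|g|^{2d})^{1/2}$.

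Now take $V=V_j$. We measure how far $e_j$ is from being uniform by the quantities
$$
\rho_{j,\ell}=\|\E_j\Phi_\ell(e_j)\|_{L^2},\qquad \rho_j=\sum_{2\le\ell\le d,\ \ell\text{ even}}\rho_{j,\ell},
$$
which are determined by $V_j$.

\begin{lemma}\label{lem:equator}
If $G$ is a nonnegative homogeneous polynomial of degree $d$ and $j\ge3$, then
$$
\E_j\av_{V_{j-1}}G\le(1+C_d\,\rho_j)\av_{V_j}G.
$$
\end{lemma}

\begin{proof}
On the unit sphere of $V_j$, decompose $G=\av_{V_j}G+\sum_{\ell=1}^dH_\ell$ into harmonics. As $G\ge0$, \eqref{eq:hyper} gives $\|H_\ell\|_{L^2}\le3^d\av_{V_j}G$. By \eqref{eq:add} and \eqref{eq:funk},
$$
\big|\E_j\av_{V_{j-1}}H_\ell\big|\le|Q_\ell(0)|\sqrt{N_\ell}\;\rho_{j,\ell}\,\|H_\ell\|_{L^2}.
$$
The factor $|Q_\ell(0)|\sqrt{N_\ell}$ vanishes for odd $\ell$. For even $\ell$, it is bounded in terms of $\ell$ by \eqref{eq:Q}.
\end{proof}

\begin{lemma}\label{lem:rho}
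For $3\le j\le n$, we have $\E\rho_j\lesssim_d(nj)^{-1/2}+j^{-5/4}$.
\end{lemma}

\begin{proof}
Condition on $V_j$, and abbreviate $e=e_j$, $u=u_j(X_j)$, and $\cG=\cG_j$. Let $e'$ and $\cG'$ be defined in the same way from an independent copy of $X_j$. In this proof, $\E_j$ integrates over both copies. Put
$$
\gamma_j=\E_j\big[\ip e{e'}^6;\cG\cap\cG'\big],\qquad \kappa_j=\E_j\big[(u/j)^2;\,u>3j/2\big].
$$
Lemma~\ref{lem:dist} and Claim~\ref{cl:pair}, both with $\eta=1$, together with \eqref{eq:tail}, give
\begin{equation}\label{eq:three}
\E\beta_j\lesssim n^{-1}+j^{-5/3},\qquad \E\gamma_j\lesssim n^{-2}+j^{-3},\qquad \E\kappa_j\lesssim j^{-2}.
\end{equation}

\smallskip\noindent\emph{Case 1: $\ell=2$.} By \eqref{eq:Q} and \eqref{eq:add}, $\rho_{j,2}^2=\E_jQ_2(\ip e{e'})=\frac j{j-1}\|\Delta_j\|^2$. Hence \eqref{eq:Delta} yields
$$
\rho_{j,2}\lesssim j^{-3/2}+(\beta_j/j)^{1/2}.
$$

\smallskip\noindent\emph{Case 2: $\ell=4$.} Put $f=(1-(u/j)^2)\one_{\cG}$. Since $\Phi_4(e)$ has norm $1$,
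$$
\rho_{j,4}\le j^{-2}\big\|\E_j[u^2\Phi_4(e)]\big\|_{L^2}+\big\|\E_j[f\,\Phi_4(e)]\big\|_{L^2}+\beta_j+\kappa_j.
$$
The map $R(x)=|P_jx|^4\,\Phi_4(P_jx/|P_jx|)$, with $R(x)=0$ when $P_jx=0$, is a homogeneous quartic polynomial with Gaussian mean zero. By \eqref{eq:quartic}, $\E_j[u^2\Phi_4(e)]=-2\sum_aR(b_a)$. By \eqref{eq:Q} and \eqref{eq:add}, the squared norm of this sum is at most a constant times
$$
\sum_{a,a'}(P_j)_{aa'}^4+j^{-2}\Big(\sum_a(P_j)_{aa}^2\Big)^2\le j+1.
$$
Next, $|f|\le3|u-j|/j$, so that $\E_jf^2\lesssim1/j$. Let $f'$ be the corresponding variable for the second copy. By the Cauchy--Schwarz inequality and \eqref{eq:Q},
$$
\big\|\E_j[f\,\Phi_4(e)]\big\|_{L^2}^2=\E_j\big[ff'Q_4(\ip e{e'})\big]\lesssim j^{-1}(\gamma_j+j^{-4})^{1/2}.
$$
Therefore
$$
\rho_{j,4}\lesssim j^{-3/2}+j^{-1/2}\gamma_j^{1/4}+\beta_j+\kappa_j.
$$

\smallskip\noindent\emph{Case 3: $\ell\ge6$.} Here $|Q_\ell(t)|\lesssim_\ell t^6+j^{-3}$, and so
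$$
\rho_{j,\ell}\le\big\|\E_j[\Phi_\ell(e);\cG]\big\|_{L^2}+\beta_j\lesssim_\ell\gamma_j^{1/2}+j^{-3/2}+\beta_j.
$$

\smallskip
In each case, the required bound follows from \eqref{eq:three}, Jensen's inequality, and $n^{-1}\le(nj)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:av}]
Put $\Lambda=\sum_{i=j+1}^n\rho_i$. By Lemma~\ref{lem:rho}, $\E\Lambda\le C_d'$ for a constant $C'_d$ depending only on $d$. Lemma~\ref{lem:equator} gives $\E_i[\exp(-C_d\rho_i)\av_{V_{i-1}}G]\le\av_{V_i}G$. Applying this for $i=j+1,\ldots,n$ in turn, we obtain
$$
\E\big[\exp(-C_d\Lambda)\av_{V_j}G\big]\le\av_{\R^n}G.
$$
Two applications of Markov's inequality prove the proposition with $L=(2/\varepsilon)\exp(2C_dC_d'/\varepsilon)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:last}}

Fix $j$. For even $m\ge2$, let $\mu_m$ be the $m$-th moment of the standard normal law, and consider the homogeneous polynomial
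$$
F_m(v)=\E\ip{X_j}v^m-\mu_m|v|^m.
$$
We first check that
\begin{equation}\label{eq:start}
\av_{\R^n}F_m^2\lesssim_m1/n.
\end{equation}
Let $y,y'$ be sign vectors, and let $g_1,g_2$ be jointly Gaussian standard variables with correlation $\tau=\ip y{y'}/n$. Writing a Gaussian vector in polar coordinates, we see that a uniform unit vector $v\in\R^n$ satisfies
$$
\E\ip yv^a\ip{y'}v^{a'}=(1+O_m(1/n))\,\E g_1^ag_2^{a'}\qquad\text{for }a,a'\in\{0,m\}.
$$
The covariance of $g_1^m$ and $g_2^m$ is an even polynomial in $\tau$ that vanishes at $0$. Hence
$$
\E\big(\ip yv^m-\mu_m\big)\big(\ip{y'}v^m-\mu_m\big)=O_m(\tau^2+1/n).
$$
Now let $y$ and $y'$ be independent copies of $X_j$ and take the expectation. Since $\E\tau^2=1/n$, we get \eqref{eq:start}.

Put $J=\max(j,2)$. By \eqref{eq:start} and Proposition~\ref{prop:av}, $\av_{V_J}F_m^2\to0$ in probability. All norms on the space of forms of degree $m$ in $J$ variables are equivalent. So the maximum of $|F_m|$ on the unit sphere of $V_J$ also tends to zero in probability. Choose a unit vector $v\in V_j\subseteq V_J$ as a function of $V_j$. We have shown that, for every even $m$,
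\begin{equation}\label{eq:moments}
\E_j\ip{X_j}v^m\to\mu_m\quad\text{in probability}.
\end{equation}

Let $h_0,h_1,\ldots$ be the orthonormal Hermite polynomials. The numbers $h_{2k}(0)^2=\binom{2k}k4^{-k}$ have divergent sum. Choose $r$ so that $S=\sum_{k\le r}h_{2k}(0)^2\ge8/\varepsilon$, and put
$$
q=S^{-1}\sum_{k\le r}h_{2k}(0)h_{2k}.
$$
This polynomial is even, $q(0)=1$, and the Gaussian mean of $q^2$ is $1/S$. Take $t>0$ such that $q(x)\ge1/2$ whenever $x^2\le t$. As $\ip{X_j}v^2\le u_j(X_j)$,
$$
\Prob_j[u_j(X_j)\le t]\le4\,\E_j\,q(\ip{X_j}v)^2.
$$
By \eqref{eq:moments}, the right side tends in probability to $4/S\le\varepsilon/2$. The left side is at most $1$, so its expectation is at most $\varepsilon/2+o(1)$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\subsection{Linear relations and close pairs}\label{ss:structure}

By \eqref{eq:lin}, a row is $\eta$-close to any fixed sign vector with probability at most
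\begin{equation}\label{eq:p}
p=3\eta^{-4}n^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Put $s=\lceil n^{3/4}\rceil$. For every fixed $J$, Lemma~\ref{lem:last} and Lemma~\ref{lem:dist} with $\eta=1$ give
$$
\sum_{j\le s}\Prob[u_j(X_j)=0]\le o(1)+O\big(s/n+J^{-2/3}\big).
$$
Thus, with high probability, $u_j(X_j)>0$ for all $j\le s$. On this event, no linear relation involves any of $X_1,\ldots,X_s$. Indeed, if $j$ is the least index occurring in a relation, then $X_j$ lies in the span of $X_{j+1},\ldots,X_n$, and $u_j(X_j)=0$.

Now fix $i>s$. Build the subspaces $V_n,\ldots,V_{s+1}$ anew from the $n-s-1$ rows $X_k$ with $k>s$ and $k\ne i$. The row $X_i$ is then a test vector at time $s+1$. If it lies in the span of those rows, its projection onto $V_{s+1}$ vanishes. By Lemma~\ref{lem:dist}, the probability that this happens while $X_i$ is $\eta$-close to no other row is $O(\eta^2/n+s^{-5/3})$. Summing over $i$, we conclude that, with probability $1-O(\eta^2)-o(1)$, every row occurring in a relation belongs to an $\eta$-close pair.

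By \eqref{eq:p}, some row belongs to two $\eta$-close pairs with probability at most $n^3p^2=o(1)$. There are more than $K$ such pairs with probability at most $n^2p/K=3\eta^{-4}/K$. It remains to choose first $\eta$ small and then $K$ large.
\end{proof}

\subsection{From close pairs to invertibility}

Fix $\varepsilon>0$, and take $\eta$ and $K$ from Theorem~\ref{thm:structure}. Define $\alpha>0$ by $\alpha^2=n^2\max_i\col(X_i)$, so that $\alpha\to0$. Call the row $X_i$ \emph{heavy} if it takes a value $x$ with $\Prob[X_i=x]>\alpha/n^2$. By Markov's inequality, a given row is heavy with probability at most $\alpha$. Hence some $\eta$-close pair contains a heavy row with probability at most $n^2p\alpha=o(1)$.

Suppose that this does not happen, that the conclusion of Theorem~\ref{thm:structure} holds, and that $A$ is singular. Then, for some $1\le k\le K$, there are distinct indices $i_1,\ldots,i_{2k}$ such that
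\begin{itemize}
\item the rows with indices $i_{2l-1}$ and $i_{2l}$ are $\eta$-close for each $l<k$, and
\item the row with index $i_{2k}$ is not heavy and lies in the span of the other $2k-1$ rows.
\end{itemize}
A subspace of dimension $r$ contains at most $2^r$ sign vectors, since its elements are determined by $r$ of their coordinates (Odlyzko \cite{Od}). For fixed indices, the probability of the two conditions is therefore at most $p^{k-1}4^k\alpha/n^2$. Summing over the indices and over $k$, we get at most
$$
\alpha\sum_{k\le K}4^k(3\eta^{-4})^{k-1}=o(1).
$$
Thus $A$ is singular with probability at most $\varepsilon+o(1)$. As $\varepsilon$ was arbitrary, Theorem~\ref{thm:main} follows. \qed

\subsection{The threshold}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
1. If $X$ is $6$-wise independent and $x$ is a sign vector, then $\E\ip Xx^6\le15n^3$. Hence $\col(X)\le\max_x\Prob[X=x]\le15/n^3$, and Theorem~\ref{thm:main} applies.

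2. By \eqref{eq:det} and Lemma~\ref{lem:dist} with $\eta=1$, the expected corank is at most a constant times $\sum_{j\le n}(n^{-1}+j^{-5/3})=O(1)$.

Suppose that the rows are identically distributed. Let $Z$ count the pairs of rows that agree up to sign, and put $\pi=\Prob[X_1=\pm X_2]$. Then $\E Z=\binom n2\pi$. By \eqref{eq:lin}, $\Prob[X_1=\pm x]\le3/n^2$ for every $x$. For $n\ge7$, it follows that
$$
\E Z^2\le(\E Z)^2+\E Z+3n\pi\le(\E Z)^2+2\,\E Z,
$$
and so
\begin{equation}\label{eq:birthday}
\Prob[Z>0]\ge\frac{\E Z}{\E Z+2}.
\end{equation}
If $Z=0$ with high probability, then $\col(X_1)\le\pi=o(n^{-2})$, and Theorem~\ref{thm:main} applies. The converse is clear.

3. Let $m$ be least with $2^m\ge n$. The extended double-error-correcting BCH code of length $2^m$ has minimum distance at least $6$, and its dual has at most $2^{2m+1}$ words \cite{MS}. Restricting the dual to $n$ coordinates gives a $5$-wise independent vector with at most $8n^2$ values. For independent copies of it, $\E Z\ge1/16-o(1)$, and \eqref{eq:birthday} bounds the singularity probability from below.

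For $n=2^m$, a random word of the first-order Reed--Muller code is $3$-wise independent. Up to sign, it is a uniformly random row of a Hadamard matrix. The corank of $A$ is then the number of rows of this Hadamard matrix that are never chosen, and its mean is $n(1-1/n)^n$.
\end{proof}

\subsection{Linear codes}

\begin{proof}[Proof of Corollary \ref{cor:codes}]
Part 1 follows from Theorem~\ref{thm:main} and \eqref{eq:birthday}.

For Part 2, we may assume that $D\le n$. Fix $\varepsilon>0$, take $\eta$ and $K$ from Theorem~\ref{thm:structure}, and work on the event described there. Rows that agree up to sign are $\eta$-close. So the assertion holds if the spans of the individual $\eta$-close pairs form a direct sum. If they do not, there are $k\le K$ disjoint $\eta$-close pairs such that the last one, say $X,X'$, has a nonzero linear combination in the span $U$ of the other pairs.

Fix the indices of these pairs. Let $W$ be the coordinatewise product of $X$ and $X'$. Since the code is linear, $W$ is independent of $X$. Whether $X$ and $X'$ are $\eta$-close depends only on $W$. Condition on $W$ and on the other pairs.

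The coordinates split into at most two nonempty sets $T$ on which $W$ is constant, and each has size at least $D$. On such a set, any linear combination of $X$ and $X'$ is a multiple of $X|_T$. Hence a nonzero combination can lie in $U$ only if $X|_T\in U|_T$ for one of these sets. The subspace $U|_T$ has codimension at least $D-2K$ in $\R^T$. By \eqref{eq:quad} and Chebyshev's inequality, it contains $X|_T$ with probability at most $2/(D-2K)$.

The total failure probability is thus at most
$$
\varepsilon+\frac4{D-2K}\sum_{k\le K}(n^2p)^k=\varepsilon+o(1).\qedhere
$$
\end{proof}

\begin{remark}
The hypothesis $D\to\infty$ cannot be dropped from Part 2. Adjoin a word of weight one to a Gold code. With probability bounded away from zero, two disjoint pairs of rows then differ in exactly that coordinate. This gives a relation between four rows that are distinct up to sign.
\end{remark}

\section{The logarithm of the determinant}\label{s:log}

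We now prove Theorem~\ref{thm:log}, following the usual expansion of \eqref{eq:det} into a martingale and a correction term \cite{Gi,NV}. A row-wise $6$-independent matrix has an $\eta$-close pair of rows with probability at most $15\eta^{-6}/n$, so it satisfies the hypothesis of the theorem.

We write $O_{\Prob}(1)$ for a quantity that is bounded in probability. Put $z_j=u_j(X_j)/j-1$ and $B=\{j:|z_j|>1/2\}$. By \eqref{eq:det},
\begin{equation}\label{eq:logdet}
\log(\det A)^2=\log n!+\sum_j\log(1+z_j).
\end{equation}
Lemma~\ref{lem:dist} with $\eta=1$ and \eqref{eq:tail} give
\begin{equation}\label{eq:summable}
\E[z_j^2;\,j\in B]+\E[z_j^4;\,j\notin B]\lesssim n^{-1}+j^{-5/3},
\end{equation}
and the sum of the right side over $j$ is bounded.

\smallskip\noindent\emph{The linear term.} By \eqref{eq:quad}, $z_n,\ldots,z_1$ are martingale differences with
$$
\E_jz_j^2=\frac2j-\frac2{j^2}\sum_a(P_j)_{aa}^2.
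$$
Claim~\ref{cl:upper} with $y=\sqrt n\,b_a$ shows that $\E(P_j)_{aa}^2\lesssim j^2/n^2$. Consequently,
\begin{equation}\label{eq:variance}
\sum_j\E_jz_j^2=2\log n+O_{\Prob}(1).
\end{equation}
By \eqref{eq:summable}, for every fixed $\varepsilon>0$ we have $\sum_j\E[z_j^2;\,|z_j|>\varepsilon\sqrt{\log n}\,]=O(1)$ for large $n$. Thus the array $z_j/\sqrt{2\log n}$ satisfies Lindeberg's condition, and its conditional variances sum to $1+o(1)$ in probability. The martingale central limit theorem \cite[Chapter~3]{HH} shows that $\sum_jz_j/\sqrt{2\log n}$ is asymptotically standard normal.

\smallskip\noindent\emph{The quadratic term.} Split $z_j^2$ according to whether $j\notin B$ or $j\in B$, and subtract from each part its conditional mean. By \eqref{eq:summable}, the first parts sum to a martingale of bounded variance, and the sum of the second parts is bounded in $L^1$. Together with \eqref{eq:variance}, this gives $\sum_jz_j^2=2\log n+O_{\Prob}(1)$.

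\smallskip\noindent\emph{The remainder.} Put $r_j=\log(1+z_j)-z_j+z_j^2/2$. For $j\notin B$, we have $|r_j|\le|z_j|^3$. By the Cauchy--Schwarz inequality and \eqref{eq:summable},
$$
\sum_j\E[|r_j|;\,j\notin B]\lesssim\sum_jj^{-1/2}\big(n^{-1}+j^{-5/3}\big)^{1/2}=O(1).
$$
For the indices in $B$, we use the hypothesis. For fixed $\eta$ and $J$, there are no $\eta$-close pairs with high probability. So, by Lemma~\ref{lem:dist}, $B$ contains an index greater than $J$ with probability $O(\eta^2+J^{-2/3})+o(1)$. Since $\eta$ is arbitrary, this probability is $O(J^{-2/3})+o(1)$. For each fixed $j$, Lemma~\ref{lem:last} and the bound $\E z_j^2\le2$ show that $r_j=O_{\Prob}(1)$. Hence $\sum_{j\in B}r_j=O_{\Prob}(1)$.

\smallskip
Substituting these estimates into \eqref{eq:logdet}, we obtain
$$
2\log|\det A|=\log(n-1)!+\sum_jz_j+O_{\Prob}(1).
$$
Subtracting $\log(n-1)!$ and dividing by $\sqrt{2\log n}$ proves Theorem~\ref{thm:log}. \qed

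\end{document}
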